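# Exotic diffeomorphisms of infinite order on rational homology 4-spheres, and the order of projective twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a closed definite 4-manifold with $b_1=0$ we construct real-valued homomorphisms on finite-index subgroups of the smooth mapping class group. They count Seiberg–Witten monopoles in one-parameter families, corrected by the variation of a relative Dirac determinant. We use them to find exotic diffeomorphisms of infinite order on a rational homology 4-sphere, and on a standard definite manifold with $\pi_1=\mathbb Z/2$ and $b_2=1$. Under blow-up, the rank we detect grows exponentially. We also prove that every essential projective twist in a definite manifold with $b_1=0$ has infinite order. This answers a question of Arabadji and Baykur.

## 1. Introduction

Manifolds are smooth, connected and oriented unless stated otherwise. Write
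$$\mathrm{Mod}(X)=\pi_0\mathrm{Diff}^+(X),\qquad \mathcal E(X)=\ker\big(\mathrm{Mod}(X)\to\pi_0\mathrm{Homeo}(X)\big).$$
The nontrivial elements of $\mathcal E(X)$ are called *exotic*.

### Previous results

Ruberman [Ru] found the first exotic diffeomorphisms of 4-manifolds. They have infinite order and live on indefinite connected sums, as do many later examples; see [BK, Ba2]. Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM] recently found examples of infinite order on closed aspherical manifolds.

For definite manifolds, the strongest result we know is due to Kang, Park and Taniguchi [KPT2]: every $\mathbb F_2$-homology 4-sphere, including $S^4$, has an exotic diffeomorphism. Their invariant takes values in $\mathbb Z/2$, and their example on $S^4$ is an involution. Relative to a boundary, they showed in [KPT1] that Seifert Dehn twists have infinite order on positive-definite fillings, following work of Konno, Mallick and Taniguchi [KMT]. Such relative statements do not by themselves pass to closed manifolds. We know of no earlier exotic diffeomorphism of infinite order on a rational homology sphere, or on any closed definite manifold with $b_1=0$.

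Arabadji and Baykur [AB] studied the *projective twist* $T_R$ along an embedded $R\cong\mathbb{RP}^2$ of normal Euler number $\pm1$. It is the quotient of the Dehn twist on $TS^2$ by the antipodal map. They call $R$ *essential* if it lifts to a sphere in a double cover, and they showed that the odd powers of $T_R$ are then nontrivial when $\pi_1$ is finite. They left its order open. In particular, they found an essential $R$ in Hitchin's definite manifold $K3/(\mathbb Z/2)^2$ and raised the question of whether $T_R$ has finite order there. If it did, Nielsen realization would fail for that manifold.

### New results

If a hypersurface $Y\subset X$ carries an action $\rho$ of $\mathbb R/\mathbb Z$, the *Dehn twist* $f_Y$ is given on a collar by $(t,y)\mapsto(t,\rho_{\beta(t)}y)$, where $\beta$ rises from $0$ to $1$. Let
$$Z_0=(S^2\times S^2)/(\text{reflection},\ \text{antipodal map}).$$
This is an $S^2$-bundle over $\mathbb{RP}^2$ and a rational homology sphere with $\pi_1=\mathbb Z/2$.

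**Theorem A.**

1. *There is a rational homology 4-sphere, with fundamental group $\mathbb Z/2*\mathbb Z/2$, that has an exotic diffeomorphism of infinite order.*
2. *For every $n\ge1$, the manifold $X_n=Z_0\#n\overline{\mathbb{CP}}{}^2$ contains a Brieskorn sphere $\Sigma(2,3,7)$ whose Dehn twist is exotic and has infinite order. Moreover,*
$$\dim\mathrm{Hom}(\mathcal E(X_n),\mathbb R)\ge 2^{n-1}.$$

**Theorem B.** *Let $X$ be closed and definite with $b_1=0$. Let $R\subset X$ be a projective plane of normal Euler number $\pm1$ such that $H_1(R;\mathbb Z)\to H_1(X;\mathbb Z)$ is nonzero. Then $T_R$ has infinite order in $\mathrm{Mod}(X)$, although $T_R^8$ is homotopic to the identity.*

Theorem B covers every essential $R$ in such a manifold, so it settles the question for Hitchin's manifold. It also applies to the diagonal $\mathbb{RP}^2$ in $(S^2\times S^2)/\pm1$. There $T_R^2$ has infinite order, yet its lift to $S^2\times S^2$ is a squared Dehn twist, which is isotopic to the identity.

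Both theorems come from one invariant. **From now on $X$ is closed and $b_1(X)=b^+(X)=0$.** Call a spin$^c$ structure $\mathfrak s$ *sharp* if $c_1(\mathfrak s)^2=\sigma(X)$, that is, if its Dirac operator has index zero. The intersection form is diagonal [Do], so sharp structures exist.

We regard a character $\chi:H_1(X)\to U(1)$ as a flat line bundle. The map $c_1$ identifies these characters with the torsion of $H^2(X;\mathbb Z)$. Let $\mathrm{Mod}(X;\mathfrak s,\chi)$ be the finite-index subgroup fixing $\mathfrak s$ and $\chi$.

**Theorem C.** *For every sharp $\mathfrak s$ and every $\chi$ there is a homomorphism*
$$\lambda_{\mathfrak s,\chi}:\mathrm{Mod}(X;\mathfrak s,\chi)\to\mathbb R,$$
*natural under diffeomorphisms, with the following properties.*

1. *Let $\Sigma\subset X$ be a Seifert fibered integral homology sphere with Rokhlin invariant $1$ and a fiber of even multiplicity. Suppose that some diffeomorphism $r$ of $X$ is the identity near $\Sigma$ and acts by $-1$ on $H^2(X;\mathbb Q)$. Then for every sharp $\mathfrak s$ there is a $\chi$ such that $\lambda_{\mathfrak s,\chi}(f_\Sigma)$ is an odd integer.*
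2. *If $R$ has normal Euler number $\pm1$ and $\chi|_R$ is nontrivial, then $\lambda_{\mathfrak s,\chi}(T_R)\equiv\pm\frac18 \pmod{\mathbb Z}$.*

When $b_2(X)=0$ we may take $r=\mathrm{id}$. So the twist along $\Sigma(2,3,7)$ has infinite order in *every* rational homology 4-sphere that contains it.

The invariants need torsion in $H_1$, so they say nothing about simply connected manifolds. We also do not decide whether a power of $T_R$ is topologically isotopic to the identity.

### Method and credits

In a one-parameter family on $X$, irreducible monopoles are isolated. Their number jumps when the family crosses the locus where the Dirac operator has a kernel. The argument of the Dirac determinant compensates for these jumps, up to a curvature term. That term is local, so it cancels when we compare $\mathfrak s$ with $\mathfrak s\otimes\chi$.

We never have to solve the monopole equations. We use only that the count is an integer and changes sign under conjugation.

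Correcting a monopole count by an index-theoretic term follows [Lim, MRS]. Lemma 3.1 is a relative form of a constraint on families due to Baraglia [Ba1]. Section 2 is an elementary substitute for the connection of Bismut and Freed [BF], using almost local parametrices as in Atiyah [At]. The determinant in Section 4 is modeled on the tau function of Segal and Wilson [SW].

## 2. A relative determinant

Operators in this section are pseudodifferential, and families are smooth. Every trace is the ordinary trace of a smoothing operator. We use $\mathrm{Tr}(PP')=\mathrm{Tr}(P'P)$ when one factor is smoothing. For operator-valued 1-forms this gives $\mathrm{Tr}(\xi\wedge\xi')=-\mathrm{Tr}(\xi'\wedge\xi)$.

Let $D_b$ be a family of first-order elliptic operators of index zero on $X$, and let $Q_b$ be a family of parametrices. With $d$ the differential in the parameter $b$, put
$$\omega^Q=\mathrm{Tr}\big((D^{-1}-Q)\,dD\big),\qquad \Omega^Q=-\mathrm{Tr}\big((dQ+Q\,dD\,Q)\wedge dD\big).$$
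The form $\omega^Q$ is defined where $D$ is invertible. The form $\Omega^Q$ is defined everywhere, since $dQ+Q\,dD\,Q$ is smoothing.

Suppose that $b$ ranges over a compact convex polygon $\Delta\subset\mathbb R^2$ and that $D$ is invertible on $\partial\Delta$. The index bundle is trivial, so there is a family $M$ of finite-rank smoothing operators with $D-M$ invertible. The Fredholm determinant
$$F=\det\big((D-M)^{-1}D\big):\Delta\to\mathbb C$$
vanishes exactly where $D$ has a kernel.

**Lemma 2.1.** $\displaystyle \oint_{\partial\Delta}\omega^Q=2\pi i\,\mathrm{wind}(F|_{\partial\Delta})+\int_\Delta\Omega^Q.$

*Proof.* Adding a smoothing family $S$ to $Q$ changes $\omega^Q$ by $-\mathrm{Tr}(S\,dD)$. It changes $\Omega^Q$ by $-\mathrm{Tr}(dS\wedge dD)$, because the other terms cancel by cyclicity. By Stokes' theorem we may therefore assume $Q=(D-M)^{-1}$.

Then $F=\det(1+QM)$ and $D^{-1}-Q=-QMD^{-1}$. Hence
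$$d\log F=\mathrm{Tr}\big(D^{-1}(dM-d(D-M)\,QM)\big)=\omega^Q+\mathrm{Tr}(Q\,dM).$$
Also $dQ+Q\,dD\,Q=Q\,dM\,Q$, which gives
$$\Omega^Q=-\mathrm{Tr}(dQ\wedge dM)=-d\,\mathrm{Tr}(Q\,dM).$$
Apply Stokes' theorem again. ∎

Call an operator *almost local* if its Schwartz kernel is supported very close to the diagonal. Cutting off its kernel makes any parametrix almost local.

An almost local operator $P$ has a twist $P_\chi$, acting on sections tensored with $\chi$: multiply its kernel by parallel transport in $\chi$ along short geodesics. Since $\chi$ is flat, twisting respects products when the supports are small enough. It also preserves traces of smoothing operators. So for almost local $Q$, the operator $Q_\chi$ is a parametrix of $D_\chi$, and
$$\Omega^{Q_\chi}=\Omega^Q. \tag{1}$$
Where both $D$ and $D_\chi$ are invertible, define
$$\omega_\chi=\omega^{Q_\chi}-\omega^Q .$$

**Lemma 2.2.** *The form $\omega_\chi$ does not depend on the almost local parametrix $Q$. Along a path, it is unchanged if $D$ is conjugated by a path of bundle isomorphisms covering an isotopy of $X$.*

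*Proof.* Two choices of $Q$ differ by an almost local smoothing family $S$, and $\mathrm{Tr}(S_\chi\,dD_\chi)=\mathrm{Tr}(S\,dD)$.

Next let $D'=U_-DU_+^{-1}$ and $Q'=U_+QU_-^{-1}$. The operators $\kappa_\pm=U_\pm^{-1}dU_\pm$ are differential operators, and
$$\omega^{Q'}-\omega^Q=\mathrm{Tr}\big((1-DQ)\kappa_-\big)-\mathrm{Tr}\big((1-QD)\kappa_+\big).$$
Lift the isotopy to $\chi$ by parallel transport. The right side consists of traces of almost local smoothing operators, so it is unchanged by twisting. ∎

## 3. The invariant

We use the standard compactness, transversality and orientation theory of the Seiberg–Witten equations [Mo].

A *datum* $p$ for a sharp $\mathfrak s$ consists of a metric, spinor bundles with Clifford multiplication representing $\mathfrak s$, and a connection $A$ on the determinant line. It has a Dirac operator $D=D_A$. Consider the equations
$$D_{A+a}\phi=0,\qquad d^+a=q(\phi),\qquad d^*a=0$$
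modulo constant gauge transformations. Here $a$ is an imaginary 1-form and $q$ is the usual quadratic map. These are the Seiberg–Witten equations perturbed by $F_A^+$.

Since $b_1=b^+=0$, the only reducible solution is $(0,0)$. The irreducible solutions have expected dimension $-1$. Over a compact family of data the whole moduli space is compact. Over an oriented family, its regular irreducible part is oriented by the complex orientation of the Dirac index and an orientation of $H^0(X;i\mathbb R)=i\mathbb R$.

Call a path $\gamma$ of data *generic* if:

- $D$ is invertible along $\gamma$;
- there are no irreducible solutions at its endpoints;
- the parametrized irreducible moduli space is regular.

That moduli space is then finite, since irreducibles cannot converge to the reducible where $D$ is invertible. Let $n(\gamma)\in\mathbb Z$ be its signed count.

Genericity can be achieved by adding to $A$ a small form, independent of the parameter and supported in any prescribed open set. Indeed, a nonzero harmonic spinor $\phi$ vanishes on no open set, and $a\mapsto a\cdot\phi$ is onto wherever $\phi\neq0$. Unique continuation for the adjoint equation then shows that the universal moduli spaces are regular, so Sard–Smale applies. The same argument for the linear equation shows that harmonic spinors occur in real codimension two.

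**Lemma 3.1.** *For one of the two orientations of $i\mathbb R$, fixed from now on, every family of data over a polygon $\Delta$ with generic edges satisfies*
$$n(\partial\Delta)+\mathrm{wind}(F|_{\partial\Delta})=0.$$

*Proof.* Perturb $A$ over the interior of $\Delta$ so that the irreducible moduli space is a regular oriented 1-manifold and $F$ vanishes transversally. The boundary of this 1-manifold contributes $n(\partial\Delta)$. Its ends can occur only at reducibles over zeros of $F$.

At such a zero, $D$ has one-dimensional kernel and cokernel. The operator $d^*\oplus d^+$ is an isomorphism onto the sum of the mean-zero functions and the self-dual forms. The $U(1)$-equivariant Kuranishi map therefore has the form
$$(b,z)\longmapsto z\,k(b,|z|^2),\qquad z\in\mathbb C,$$
where $k$ is smooth and $k(\cdot,0)$ is a nowhere-zero multiple of $F$.

The nearby irreducibles are the zeros of $k$ with $|z|^2>0$. They form exactly one end. Its sign is the local degree of $F$, up to a universal sign determined by the orientation of $i\mathbb R$. Counting ends and boundary points proves the lemma. ∎

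Together, Lemmas 2.1 and 3.1 give
$$n(\partial\Delta)+\frac1{2\pi i}\oint_{\partial\Delta}\omega^Q=\frac1{2\pi i}\int_\Delta\Omega^Q. \tag{2}$$

Replacing the spinor bundles by their complex conjugates turns $\gamma$ into a path $\bar\gamma$ for $\bar{\mathfrak s}$ and identifies the moduli spaces. This preserves the orientation of the Dirac index, whose complex dimension is zero, and reverses the orientation of $i\mathbb R$. Thus
$$n(\bar\gamma)=-n(\gamma). \tag{3}$$

Now suppose that $\gamma$ and $\gamma\otimes\chi$ are both generic, and set
$$\delta(\gamma)=n(\gamma\otimes\chi)-n(\gamma)+\mathrm{Re}\,\frac1{2\pi i}\int_\gamma\omega_\chi .$$
By Lemma 2.2 this does not depend on how the spinor bundles along $\gamma$ are identified.

Use the standard identification of the spinor bundles of different metrics. The data then form the convex set of pairs $(g,A)$. By (1) and (2), the sum of $\delta$ around any polygon is zero. So $\delta(\gamma)=\delta(p,p')$ depends only on the endpoints, and
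$$\delta(p,p')+\delta(p',p'')=\delta(p,p'').$$

Transporting a generic endpoint $p$ by a path of gauge transformations, or by an isotopy, gives a path with no irreducible solutions. On it $\omega_\chi=0$ by Lemma 2.2, so $\delta=0$. The gauge group is connected because $b_1=0$, so $\delta$ depends only on gauge classes.

**Definition.** For a diffeomorphism $f$ preserving $\mathfrak s$ and $\chi$, put
$$\lambda_{\mathfrak s,\chi}(f)=\delta(p,f^*p).$$

We have $\delta(f^*p,f^*p')=\delta(p,p')$. With additivity, this shows that $\lambda_{\mathfrak s,\chi}$ is independent of $p$ and is a homomorphism. By the preceding paragraph it vanishes on diffeomorphisms isotopic to the identity. The construction also gives
$$\lambda_{\mathfrak s,\chi}(gfg^{-1})=\lambda_{g^*\mathfrak s,\,g^*\chi}(f),\qquad \lambda_{\mathfrak s\otimes\chi,\,\chi^{-1}}=-\lambda_{\mathfrak s,\chi}. \tag{4}$$

## 4. The invariant of a Dehn twist

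Let $Y\subset X$ be a rational homology 3-sphere with a circle action $\rho$. Fix an invariant metric on $Y$ and a neck $[-3,3]\times Y\subset X$. Since $b_1(X)=0$, the slice $t=0$ separates $X$ into $X_-$ and $X_+$. Take $\beta=0$ for $t\le-1$ and $\beta=1$ for $t\ge1$.

Give $\mathfrak s|_Y$ a connection with flat determinant line; it is unique up to gauge. Call a datum *adapted* if it is the corresponding product on the neck. There $D=\partial_t+B$, where $B$ is the Dirac operator of $Y$. Let $\Pi$ be the projection onto the nonnegative eigenspaces of $B$.

Locally, the spinor bundle of $Y$ is a spin bundle tensored with a flat line bundle. So the flow $\rho$ lifts to spinors, with generator the spinorial Lie derivative $L$. The operator $L$ is skew-adjoint and commutes with $B$. The time-one map covers the identity and preserves both Clifford multiplication and the connection, so it is a constant:
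$$e^{L}=e^{2\pi i\alpha(\mathfrak s)},\qquad \alpha(\mathfrak s)\in\mathbb R/\mathbb Z .$$
Hence $e^{\beta L}$ extends by constants to a lift $\tilde f$ of $f_Y$. In particular, $f_Y$ preserves every spin$^c$ structure, and therefore every $\chi$.

Let $I(\mathfrak s)$ be the complex index of $D$ on $X_-$ with the Atiyah–Patodi–Singer condition $(1-\Pi)\phi|_Y=0$. For $t>0$ put
$$\Theta_{\mathfrak s}(t)=\mathrm{Tr}\big(Le^{-tB}\Pi\big)\in i\mathbb R .$$

**Proposition 4.1.** *There is a real-valued function $\Lambda$ on the sharp spin$^c$ structures with the following properties.*

- (a) $\Lambda(\mathfrak s)\equiv I(\mathfrak s)\,\alpha(\mathfrak s)\pmod{\mathbb Z}$.
- (b) $\Lambda(\bar{\mathfrak s})=-\Lambda(\mathfrak s)$. *If a diffeomorphism $r$ is the identity on the neck, then* $\Lambda(r^*\mathfrak s)=\Lambda(\mathfrak s)$.
- (c) $\displaystyle \lambda_{\mathfrak s,\chi}(f_Y)=\Lambda(\mathfrak s\otimes\chi)-\Lambda(\mathfrak s)-\frac1{2\pi i}\lim_{t\to0^+}\big(\Theta_{\mathfrak s\otimes\chi}(t)-\Theta_{\mathfrak s}(t)\big).$

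*Proof.*

**Step 1: definition of $\Lambda$.** Start with an adapted datum $p$. For $\theta\in[0,1]$, pull it back on the neck by $(t,y)\mapsto(t,\rho_{\theta\beta(t)}y)$, using the lifted flow. This does not change it where $|t|\ge1$. We obtain a path $\gamma_p$ from $p$ to $f_Y^*p$, with Dirac operators
$$D_\theta=e^{\theta\beta L}De^{-\theta\beta L}=D-\theta\beta'L .$$
Perturb $p$ outside the neck so that $\gamma_p$ is generic.

On $\mathbb R\times Y$, the operator $\partial_t+B$ has the fundamental solution
$$E(t,t')=\begin{cases}e^{-(t-t')B}\,\Pi,&t>t',\\ -e^{-(t-t')B}(1-\Pi),&t<t'.\end{cases}$$
Restricting kernels to the neck, write
$$e^{-\theta\beta L}D_\theta^{-1}e^{\theta\beta L}=E+K_\theta . \tag{5}$$
The left side and $E$ are both two-sided local inverses of $\partial_t+B$. So $K_\theta$ has a smooth kernel, with $\partial_tK_\theta=-BK_\theta$ and $\partial_{t'}K_\theta=K_\theta B$. Since $L$ commutes with $B$, the trace $\mathrm{Tr}(LK_\theta(t,t))$ over $Y$ does not depend on $t$. Define
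$$\Lambda(\mathfrak s)=n(\gamma_p)-\frac1{2\pi i}\int_0^1\mathrm{Tr}\big(LK_\theta(0,0)\big)\,d\theta . \tag{6}$$

**Step 2: independence of $p$.** Let $Q_Y$ be an almost local parametrix on $\mathbb R\times Y$ that commutes with translations and with $e^{\theta L}$. For example, multiply $E$ by a cutoff function of distance.

Because $H^1(Y;\mathbb Z)=0$, any two adapted data can be put on the same bundles so that they agree on the neck. Join them by a generic path $p_u$ of adapted data. The paths $\gamma_{p_u}$ form a family over the $(u,\theta)$-square.

Let $Q_u$ be almost local parametrices for $p_u$. Let $\zeta$ be a cutoff equal to $1$ on $|t|\le2$ and supported in $|t|<5/2$. Over the square use the parametrices
$$Q=e^{\theta\beta L}Q_Ye^{-\theta\beta L}\,\zeta+Q_u(1-\zeta).$$
The $\theta$-derivatives of $Q$ and $D$ are supported very near $|t|\le1$. Their $u$-derivatives are supported outside $|t|\le 3/2$. Since $Q$ is almost local, $\Omega^Q=0$.

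The edges $\theta=0$ and $\theta=1$, with their parametrices, are conjugate by the fixed map $\tilde f$. Their contributions to (2) therefore cancel. On each of the other two edges, (5) and $\int\beta'=1$ give
$$n(\gamma_p)+\frac1{2\pi i}\int_{\gamma_p}\omega^Q=\Lambda(\mathfrak s)-\frac{c(\mathfrak s)}{2\pi i},\qquad c(\mathfrak s)=\mathrm{Tr}\big(L\,(E-Q_Y)(0,0)\big). \tag{7}$$
The constant $c(\mathfrak s)$ does not depend on $p$. So (2) shows that $\Lambda(\mathfrak s)$ does not either.

**Step 3: boundary values.** Let $H_\pm$ be the space of values on $Y$ of smooth solutions of $D\phi=0$ on $X_\pm$. Put $P_\theta=\Pi+K_\theta(0,0)$. We claim that $P_\theta$ is the projection onto $e^{-\theta L}H_+$ along $H_-$.

Let $v$ be a spinor on $Y$, and apply (5) to $v$ times the delta function at $t=0$. The result solves $(\partial_t+B)\phi=0$ for $t\ne0$. Its limit from the right is $P_\theta v$, and its limit from the left is $(P_\theta-1)v$. The left part extends over $X_-$. The right part extends over $X_+$ after applying $e^{\theta L}$. Thus
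$$P_\theta v\in e^{-\theta L}H_+,\qquad (1-P_\theta)v\in H_- .$$
These two spaces meet only in $0$, since a common element would give an element of $\ker D_\theta$. This proves the claim.

The operator $D$ is onto on $X_-$ when no boundary condition is imposed: extend a section to $X$ and apply $D^{-1}$. So $I(\mathfrak s)$ is the index of $1-\Pi:H_-\to\mathrm{im}(1-\Pi)$. For two projections that differ by a smoothing operator, this relative index is the trace of their difference. Hence
$$I(\mathfrak s)=-\mathrm{Tr}(P_0-\Pi).$$

**Step 4: proof of (a).** Add finitely many joint eigenlines of $B$ and $L$ to $\mathrm{im}\,\Pi$, or remove finitely many, to obtain an orthogonal projection $\Pi'$ with $\mathrm{Tr}(P_0-\Pi')=0$. It commutes with $L$. Every eigenvalue of $L$ lies in $2\pi i(\alpha+\mathbb Z)$, so
$$\frac1{2\pi i}\mathrm{Tr}\big(L(\Pi'-\Pi)\big)\equiv-I(\mathfrak s)\alpha(\mathfrak s)\pmod{\mathbb Z}. \tag{8}$$

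The maps $P_0:\mathrm{im}\,\Pi'\to H_+$ and $1-P_0:\ker\Pi'\to H_-$ have index zero. Correct them to isomorphisms by finite-rank operators. Their sum is an invertible operator $\Psi_0$, with $\Psi_0-1$ smoothing and $P_0=\Psi_0\Pi'\Psi_0^{-1}$. Put
$$\Psi_\theta=e^{-\theta L}\Psi_0\Pi'e^{\theta L}+\Psi_0(1-\Pi').$$
By Step 3, $\Psi_\theta$ is invertible and $P_\theta=\Psi_\theta\Pi'\Psi_\theta^{-1}$. Also $\Psi_\theta-1$ is smoothing and $\dot\Psi=-[L,\Psi]\Pi'$. Now
$$L(P_\theta-\Pi')=[L,\Psi]\,\Pi'\Psi^{-1}+[\Psi-1,\;L\Pi'\Psi^{-1}].$$
The last commutator has trace zero. Therefore
$$\mathrm{Tr}\big(L(P_\theta-\Pi')\big)=-\frac{d}{d\theta}\log\det\Psi_\theta .$$
Since $e^L$ is a scalar, $\Psi_1=\Psi_0$. So the integral of this trace over $[0,1]$ lies in $2\pi i\mathbb Z$. With (6) and (8), this proves (a) and shows that $\Lambda$ is real.

**Step 5: proof of (b) and (c).** Conjugating the spinor bundles conjugates traces. The integral in (6) is imaginary, so it changes sign. So does $n(\gamma_p)$, by (3). Pulling back by $r$ preserves the whole construction. This proves (b).

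For (c), apply (7) to $\mathfrak s$ and to $\mathfrak s\otimes\chi$, using the twisted parametrix for the latter. For $t>0$, the trace $\mathrm{Tr}(LQ_Y(t,0))$ is unchanged by twisting. Since $E-Q_Y$ has a smooth kernel,
$$c(\mathfrak s\otimes\chi)-c(\mathfrak s)=\lim_{t\to0^+}\big(\Theta_{\mathfrak s\otimes\chi}(t)-\Theta_{\mathfrak s}(t)\big).$$
This gives (c). ∎

## 5. Seifert twists

### Proof of Theorem C(1)

The spin$^c$ structure on $\Sigma$ comes from its spin structure. The involution $\rho_{1/2}$ fixes the fiber of even multiplicity and rotates its normal planes by $\pi$. A spin lift of this rotation has square $-1$. So $e^L=-1$ and $\alpha=\frac12$.

By the index and signature theorems of [APS],
$$I(\mathfrak s)=\frac{c_1(\mathfrak s|_{X_-})^2-\sigma(X_-)}8+w,$$
where $w$ depends only on the oriented Riemannian manifold $\Sigma=\partial X_-$. The form of $X_-$ is an orthogonal summand of the diagonal form of $X$, so it is spanned by some of the diagonal basis vectors. The class $c_1(\mathfrak s)$ has all coordinates $\pm1$. Hence the fraction vanishes and $I(\mathfrak s)=w$.

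Now take a spin 4-manifold $V$ with boundary $\Sigma$. The same boundary problem on $V$ is quaternionic-linear, so its complex index $-\sigma(V)/8+w$ is even. The Rokhlin invariant $\sigma(V)/8$ is odd, so $w$ is odd. Proposition 4.1(a) gives
$$\Lambda(\mathfrak s)\in\tfrac12+\mathbb Z .$$

The structures $r^*\bar{\mathfrak s}$ and $\mathfrak s$ have the same rational Chern class. So $r^*\bar{\mathfrak s}=\mathfrak s\otimes\chi$ for some $\chi$. This character is trivial on $\Sigma$, so the limit in Proposition 4.1(c) vanishes. Choose the neck inside the region where $r$ is the identity. Then (b) and (c) give
$$\lambda_{\mathfrak s,\chi}(f_\Sigma)=\Lambda(r^*\bar{\mathfrak s})-\Lambda(\mathfrak s)=-2\Lambda(\mathfrak s),$$
which is an odd integer. ∎

### Topological input

From now on $\Sigma=\Sigma(2,3,7)$, with either orientation. It is $\pm1$ surgery on the figure-eight knot, and its Rokhlin invariant is $1$. We use two known theorems.

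- **Kawauchi [Ka], Levine [Le, Theorem 1.1].** The figure-eight knot bounds a smooth disk in $Z_0\setminus \mathring B^4$.
- **Orson–Powell [OP, Theorem A].** Let $V$ be a compact simply connected topological 4-manifold whose boundary is a nonempty union of integral homology spheres. Consider the homeomorphisms that fix $\partial V$ and act trivially on $H_2(V)$, up to isotopy rel boundary. They form the group $H^1(V,\partial V;\mathbb Z/2)$ if $V$ is spin, and the trivial group otherwise.

### Proof of Theorem A(1)

We use a rational ball bounded by $\Sigma$, as first found by Fintushel and Stern [FS].

Let $\mathsf A=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ act on $T^2$. Its mapping torus is nonorientable. Over it, take the interval bundle with orientable total space. The boundary of this bundle is the mapping torus of $\mathsf A^2$. That is $0$-surgery on the figure-eight knot, and its zero section is the core of the surgery torus.

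Attach a 2-handle along the zero section, with the framing that changes the surgery slope to $1$. The result $W$ has boundary $\Sigma$, and
$$\pi_1W=\langle\,\mathbb Z^2,\ t\mid tvt^{-1}=\mathsf Av,\ t^2=1\,\rangle=\mathbb Z/2,$$
because $\mathsf A^2-1=\mathsf A$ is invertible over $\mathbb Z$. The manifold $W$ has connected boundary and Euler characteristic $1$, so it is a rational ball.

Let $X=W\cup_\Sigma-W$. This is a rational homology sphere. The perfect group $\pi_1\Sigma$ maps trivially to $\pi_1W$, so $\pi_1X=\mathbb Z/2*\mathbb Z/2$. By Theorem C(1) with $r=\mathrm{id}$, the twist $f_\Sigma$ has infinite order. It remains to show that $f_\Sigma^2$ is topologically isotopic to the identity.

By Freedman's theorems [FQ], $\Sigma$ bounds a contractible topological manifold $C$, whose double is $S^4$. Put $J=C\#-C$. This is a simply connected homology cobordism from $\Sigma$ to itself. Gluing its two ends together gives $S^1\times S^3$, in which $\Sigma$ generates $H_3$. Thus $D^2\times S^3$ is a simply connected homology cobordism, rel boundary, from $\Sigma\times[0,1]$ to $J$.

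Attach this cobordism to $W\times[0,1]$ along $\partial W\times[0,1]$. We obtain a cobordism rel boundary from $W$ to $W\cup J$. By van Kampen's theorem both ends carry its fundamental group $\mathbb Z/2$. By excision both inclusions are homology equivalences with $\mathbb Z[\mathbb Z/2]$ coefficients. So it is an $h$-cobordism.

The Whitehead group of $\mathbb Z/2$ vanishes, and the topological $s$-cobordism theorem holds in this dimension for finite groups [FQ, Theorem 7.1A]. Hence $W\cong W\cup J$ rel boundary.

Represent $f_\Sigma$ by a twist in a very thin collar of $\partial W$. The homeomorphism carries it to a map supported in $J$. Since $H_2(J)=0$ and $H^1(J,\partial J;\mathbb Z/2)=\mathbb Z/2$, its square is topologically isotopic to the identity by [OP]. So $f_\Sigma^2$ is exotic and has infinite order. ∎

### Proof of Theorem A(2)

Let $U$ be $B^4$ with a $(-1)$-framed 2-handle attached along the figure-eight knot. Its boundary is $\Sigma$.

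**Lemma 5.1.** *Some diffeomorphism of $U$ is the identity near $\partial U$ and acts by $-1$ on $H_2(U)$.*

*Proof.* Realize the Borromean rings as ellipses $k_1,k_2,k_3$ in the coordinate planes, with framings $-1,-1,+1$. Blowing down $k_2$ and $k_3$ turns $k_1$ into the $(-1)$-framed figure-eight knot. Blowing down $k_1$ and $k_2$ instead turns $k_3$ into a trefoil.

Consider the rotation by $\pi$ about the axis perpendicular to the plane of $k_3$. It preserves the orientation of $k_3$ and reverses those of $k_1$ and $k_2$. It extends over the surgery tori.

In the first description, it gives an orientation-preserving diffeomorphism of $S^3$ that reverses the figure-eight knot. By Cerf's theorem this extends over $B^4$, and it then extends over the 2-handle. The resulting diffeomorphism of $U$ acts by $-1$ on $H_2$.

In the second description, its restriction to $\Sigma$ extends a diffeomorphism of the trefoil exterior that preserves the oriented meridian and longitude. The mapping class group of the trefoil exterior has order two, and its generator, the strong inversion, reverses both curves. So the restriction to $\Sigma$ is isotopic to the identity. Use this isotopy to correct the diffeomorphism in a collar. ∎

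The slice disk embeds the $0$-trace of the figure-eight knot in $Z_0$. Blowing up a point on the core of its 2-handle gives an embedding $U\subset X_1$ that carries all of $H_2(X_1;\mathbb Q)$. Make the remaining $n-1$ blow-ups outside $U$.

Lemma 5.1, together with complex conjugation on the remaining summands, gives a diffeomorphism $r$ of $X_n$ as required in Theorem C(1). The invariant vanishes for the trivial character. So, with $\chi$ the unique nontrivial character,
$$\lambda_{\mathfrak s,\chi}(f_\Sigma)\ \text{ is odd for every sharp }\mathfrak s. \tag{9}$$
The twist can be supported in $U$, where it acts trivially on homology. By [OP] it is topologically isotopic to the identity. So $f_\Sigma$ is exotic and has infinite order.

We now prove the rank bound. The action of a diffeomorphism on spin$^c$ structures depends only on its homotopy class [Go]. We therefore have a homomorphism
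$$\ell:\mathcal E(X_n)\to\{\text{real functions on sharp structures}\},\qquad \ell(f)(\mathfrak s)=\lambda_{\mathfrak s,\chi}(f).$$
By (4), $\ell(f)(\mathfrak s\otimes\chi)=-\ell(f)(\mathfrak s)$.

Let $E_1,\dots,E_n$ be the exceptional spheres and put $\epsilon_i(\mathfrak s)=\langle c_1(\mathfrak s),E_i\rangle$. Every vector in $\{\pm1\}^n$ occurs for some sharp $\mathfrak s$.

Let $\Phi$ be a fiber of $Z_0\to\mathbb{RP}^2$ disjoint from the $E_i$. It meets a section once, so it represents the nonzero torsion class. It is therefore Poincaré dual to $c_1(\chi)$. For $i\ne j$, tubing gives embedded $(-2)$-spheres $S$ and $S'$ in the classes $E_i+E_j$ and $E_i+E_j+\Phi$.

The Dehn twist along a $(-2)$-sphere acts on spin$^c$ structures by
$$\mathfrak s\mapsto\mathfrak s+\tfrac12\langle c_1(\mathfrak s),S\rangle\,\mathrm{PD}[S].$$
Indeed, the change is a multiple of $\mathrm{PD}[S]$ because the twist is supported near $S$, and the Picard–Lefschetz formula determines the multiple.

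Let $g_{ij}$ be the product of the twists along $S$ and $S'$. It sends $\mathfrak s$ to $\mathfrak s\otimes\chi$ if $\epsilon_i=\epsilon_j$, and it fixes $\mathfrak s$ otherwise. By (4),
$$\ell(g_{ij}fg_{ij}^{-1})=-\epsilon_i\epsilon_j\,\ell(f).$$
The subgroup $\mathcal E(X_n)$ is normal. So the image of $\ell$ contains $\ell(f_\Sigma)\prod_{i\in T}\epsilon_i$ for every subset $T\subset\{1,\dots,n\}$ of even size. The monomials $\prod_{i\in T}\epsilon_i$ are linearly independent, and $\ell(f_\Sigma)$ vanishes nowhere by (9). Hence these $2^{n-1}$ functions are linearly independent. ∎

## 6. Projective twists

### Proof of Theorem C(2)

A tubular neighborhood $N$ of $R$ is the disk tangent bundle of $\mathbb{RP}^2$, with one of its two orientations. By definition [AB, §2.2], $T_R^{\pm1}$ is the twist $f_Y$ along $Y=\partial N$ for the geodesic flow of $\mathbb{RP}^2$.

The unit tangent bundle of $S^2$ is $SO(3)$. On it, the differential of the antipodal map is the geodesic flow at time $\pi$. Thus
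$$Y=SU(2)/\langle i\rangle,\qquad \rho_\theta=\text{right multiplication by }e^{\pi i\theta/2}.$$
Use the round metric on $Y$, and take $X_-=N$.

**The index vanishes.** Give the disk bundle of $TS^2$ a connection metric whose fibers are small, nonnegatively curved caps with cylindrical ends. It has positive scalar curvature and is invariant under the antipodal map. Its boundary is a Berger metric with short fibers.

Lengthening the fibers joins this boundary metric to the round one through invariant metrics of positive scalar curvature. Such a path gives a collar of positive scalar curvature [GL]. So $N$ has a metric of positive scalar curvature that is a round product near $Y$.

Every spin$^c$ structure on $N$ has a flat determinant connection, because $H^2(N;\mathbb Z)=\mathbb Z/2$. The Lichnerowicz formula now gives $I=0$. By Proposition 4.1(a), both $\Lambda(\mathfrak s)$ and $\Lambda(\mathfrak s\otimes\chi)$ are integers.

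**The structures on $Y$.** Right multiplication by $e^{i\vartheta}$ acts on the spinors of $S^3$ with integer weights $m$. The four spin$^c$ structures on $Y$ are indexed by $j\in\mathbb Z/4$. The sections of the $j$-th one are the spinors on $S^3$ whose weights satisfy $m\equiv j \pmod 4$. On weight $m$, the operator $L$ acts by $\pi im/2$. Conjugation sends $j$ to $-j$.

The manifold $N$ is not spin, since $w_2(N)=w_1(\mathbb{RP}^2)^2\ne0$. So conjugation exchanges its two spin$^c$ structures, which are $\mathfrak s|_N$ and $(\mathfrak s\otimes\chi)|_N$. They remain distinct on $Y$, because $\pi_1Y\to\pi_1N$ is onto. Their restrictions are therefore $j=1$ and $j=-1$, in some order.

**The spectral term.** Let $V_a$ be the irreducible $SU(2)$-representation of dimension $a+1$. The Dirac eigenvalues of $S^3$ are $\pm(a+\frac32)$ for $a\ge0$. As representations of $SU(2)\times SU(2)$, the eigenspaces are $V_a\otimes V_{a+1}$ for one sign and $V_{a+1}\otimes V_a$ for the other [Hi].

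Odd weights occur only when the right-hand factor is $V_{2k-1}$ with $k\geq1$. In that representation, the sum of the weights congruent to $1$ minus the sum of those congruent to $-1$ is
$$2\big(1-3+\dots+(-1)^{k-1}(2k-1)\big)=(-1)^{k-1}\,2k .$$
In the positive spectrum, $V_{2k-1}$ occurs with multiplicity $2k+e$ and eigenvalue $2k+e/2$, where $e=\pm1$ depends on the orientation. Hence
$$\Theta_{j=1}(t)-\Theta_{j=-1}(t)=\frac{\pi i}2\sum_{k\ge1}(-1)^{k-1}\,2k\,(2k+e)\exp\big(-t(2k+e/2)\big).$$
The Abel sums of $\sum(-1)^{k-1}k$ and $\sum(-1)^{k-1}k^2$ are $\frac14$ and $0$. So the limit as $t\to0^+$ is $\pm\pi i/4$. Proposition 4.1(c) gives $\lambda_{\mathfrak s,\chi}(T_R)\in\pm\frac18+\mathbb Z$. ∎

### Proof of Theorem B

Orient $X$ so that $b^+=0$, and choose a sharp $\mathfrak s$. The generator of $H_1(R)$ has nonzero image in the finite group $H_1(X)$, so some character $\chi$ is nontrivial on it. By Theorem C(2), a homomorphism to $\mathbb R$ is nonzero on $T_R$. Hence $T_R$ has infinite order.

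For the homotopy statement, the obstructions to a homotopy from $T_R^2$ to the identity rel $\partial N$ lie in
$$H^k(N,\partial N;\pi_kN)\cong H_{4-k}(\mathbb{RP}^2;\pi_k\mathbb{RP}^2),\qquad k=2,3,4,$$
with local coefficients. These groups are $\mathbb Z$, $\mathbb Z/2$ and $\mathbb Z/2$.

By transfer, the first group injects into the corresponding group of the double cover. There $T_R^2$ lifts to a squared Dehn twist, which is isotopic to the identity rel boundary [Se]. So the first obstruction vanishes.

The map $T_R^2$ acts trivially on homotopy groups, so squaring doubles the lowest remaining obstruction. Squaring twice kills both remaining obstructions. Thus $T_R^8\simeq\mathrm{id}$ rel $\partial N$. ∎

**Remark.** Applying Theorem B to the double of $N$ shows that $T_R$ has infinite order in $\pi_0\mathrm{Diff}(N,\partial N)$. This local statement is asserted in §2.2 of the arXiv version of [AB]. The argument there would also show that no nonzero power of $T_R$ is homotopic to the identity rel boundary, contrary to the above. It takes the antipodal map to act by $-1$ on $H_2(S^2,S^1)$, whereas that map preserves the orientation of the equator. Theorem B supplies a proof of the local statement.
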